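\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\spe}{\mathrm{sp}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Polynomial bijections over function fields]{Polynomial bijections over function fields of characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a function field $K$ of characteristic zero, we show that no polynomial induces a bijection $K\times K\to K$. For fields such as $\Qq(t)$, this was known under the weak Bombieri--Lang conjecture. The proof rests on an analog of Hilbert's irreducibility theorem for curves: a curve of positive genus over $K(T)$ has infinitely many specializations whose $K$-rational points all come from $K(T)$. This also answers Schinzel's problem on equations with a parameter, in positive genus, over these fields. Number fields are not covered.
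\end{abstract}

\maketitle

\section{Introduction}

\subsection{Topic of the paper}

Given an infinite field $K$, the {\it Polynomial Bijection Problem} asks whether some $f\in K[x,y]$ induces a bijection $K\times K\to K$. The question is best known for $K=\Qq$; see \cite{MO10}. Injectivity alone is not expected to be an obstacle. Polynomial injections were constructed by Cornelissen over function fields \cite{Cor99}, and by Poonen over number fields under the Bombieri--Lang conjecture \cite{Poo10}.

A negative answer therefore calls for a member of the family of curves $f(x,y)=s$, $s\in K$, with no rational point. Such a member is hard to exhibit, as there may be no local obstruction; see \cite[\S1]{CZ26} for a recent discussion. Completing a strategy of Tao \cite{Tao19}, Bresciani \cite{Bre25} proved that the weak Bombieri--Lang conjecture rules out polynomial bijections over every field finitely generated over $\Qq$. To our knowledge, no such field had been handled unconditionally.

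\subsection{Bijections}

By a {\it function field}, we mean a finitely generated transcendental extension of an arbitrary field. Examples are $\Qq(t)$, $\overline{\Qq}(t)$, $\Qq_p(t)$, $\Cc(t_1,t_2)$, and their finite extensions.

\begin{theorem}\label{thm bij}
Let $K$ be a function field of characteristic zero and $f\in K[x,y]$. If $f$ is injective on $K\times K$, then it omits infinitely many values in $K$. In particular, there is no polynomial bijection $K\times K\to K$.
\end{theorem}

This removes the conjecture from Bresciani's result on bijections for all finitely generated fields of characteristic zero, except number fields. We stress that the case $K=\Qq$ is not settled here. The statement is false in characteristic 2; see \S6.

\subsection{Families of curves}

Theorem \ref{thm bij} is derived from the following result. Curves are smooth, projective, and geometrically connected, unless stated otherwise. See \S2.1 for the specialization map.

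\begin{theorem}\label{thm spec}
Let $K$ be a function field of characteristic zero and $X$ a curve over $K(T)$ of genus at least $1$. Then, for infinitely many $s\in K$, the specialization map $X(K(T))\to X_s(K)$ is bijective.
\end{theorem}

With $X$ a finite scheme, such a statement is a form of Hilbert's irreducibility theorem. With $X$ a curve, it relates to a problem of Schinzel: if an equation $F(s,x,y)=0$ is solvable for each value $s$ of the parameter, is it solvable in rational functions of the parameter? Over $\Qq$, the answer is positive for conics \cite{DLS66}. In genus 1, it is negative under the parity conjecture \cite{CS82}.

\begin{corollary}\label{cor}
Let $K$ be a function field of characteristic zero.

\noindent{\rm(1)} Let $F\in K[T,x,y]$ be irreducible over $\overline{K(T)}$, and assume that $F=0$ has geometric genus at least $1$. If $F(s,x,y)=0$ has a solution in $K^2$ for all but finitely many $s\in K$, then $F(T,x,y)=0$ has a solution in $K(T)^2$.

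\noindent{\rm(2)} Given an elliptic curve $E$ over $K(T)$, one has $E_s(K)\cong E(K(T))$ for infinitely many $s\in K$.
\end{corollary}

The closest earlier results are geometric. Over $\Cc$, Graber, Harris, Mazur, and Starr \cite{GHMS05} showed that sections of a family over very general curves of the base force the existence of a subfamily with rationally connected fibers. Graber and Starr \cite{GS13} proved a restriction theorem for sections of abelian schemes. Proposition \ref{extension} below is a statement of the same nature, and Theorem \ref{thm spec} is close to these results when the constant field is uncountable and algebraically closed. However, a very general curve need not be defined over a countable field such as $\Qq$, whereas our element $s$ has to lie in $K$.

Our proof has two steps. First, we show that a rational point which persists as $s$ varies among the functions of a given large degree comes from $K(T)$. This uses a kernel bundle, in the spirit of Green's infinitesimal proof of the Noether--Lefschetz theorem \cite{Gre88}. Second, we find $s\in K$ at which all points persist. In genus at least 2, this follows from a finiteness property which is uniform in $s$. In genus 1, we use the method of Serre, Terasoma, and Andr\'e for preserving Picard numbers under specialization \cite{Ser97,Ter85,And96}.

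\subsection{Framework of the paper}

Standard tools are gathered in \S2. The two steps above are carried out in \S3 and \S4, respectively. We combine them in \S5, where Theorem \ref{precise} gives a more precise version of Theorem \ref{thm spec}. The assumptions are discussed in \S6.

\section{Basics}

All fields in \S2--\S5 have characteristic zero.

\subsection{Specializations}

Let $K$ be a field and $X$ either a curve or a finite \'etale scheme over $K(T)$. Then, $X$ is the generic fiber of a smooth projective scheme over a dense open subset $U$ of $\Pp^1_K$. Denote the fiber at $s\in U(K)$ by $X_s$. Points of $X(K(T))$ extend to sections over $U$, whence a map
\[
\spe_s:X(K(T))\longrightarrow X_s(K).
\]
Two models agree after shrinking $U$, so this is well-defined for all but finitely many $s$.

\subsection{Fibered surfaces}

Here, the base field is algebraically closed. A {\it fibration of genus $g$} is a morphism $p:Y\to B$ from a smooth projective surface onto a curve, whose generic fiber is a curve of genus $g\geq1$. Let $q$ be the genus of $B$, and set
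\[
\chi(Y/B)=\chi(\cO_Y)-(g-1)(q-1)=\deg p_*\omega_{Y/B}.
\]
This integer depends only on the generic fiber. We use three classical facts.

\noindent(F1) One has $\chi(Y/B)\geq0$. If equality holds and $Y$ is relatively minimal, then the smooth fibers are isomorphic to one another, and every singular fiber is a multiple fiber; see \cite[Theorem III.18.2]{BHPV04}.

\noindent(F2) If $Y$ is relatively minimal and $g\geq2$, then $\omega_{Y/B}^2\geq(4-4/g)\,\chi(Y/B)$; see \cite{Xia87}.

\noindent(F3) If $Y$ has non-negative Kodaira dimension and $C\subset Y$ is a smooth curve, then $(K_Y+C)^2\leq3\,(c_2(Y)+2g(C)-2)$. This is the logarithmic Miyaoka--Yau inequality; see \cite{Miy84}.

\begin{lemma}\label{selfint}
Let $\sigma$ be a section of a fibration $Y\to B$ of genus $g$.

\noindent{\rm(1)} One has $-\sigma^2\geq\chi(Y/B)/g^2$.

\noindent{\rm(2)} If $\chi(Y/B)>g$, then $-\sigma^2\leq3c_2(Y)-K_Y^2+2q-2$.
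\end{lemma}

\begin{proof}
For (1), we may take $Y$ relatively minimal, since contractions do not decrease $\sigma^2$. Set $\omega=\omega_{Y/B}$. By adjunction, $-\sigma^2=\omega\cdot\sigma$. If $g=1$, this equals $\chi(Y/B)$ by the canonical bundle formula. If $g\geq2$, the class $\omega-(2g-2)\sigma$ has degree zero on the fibers, so its square is at most $0$ by the Hodge index theorem. This reads $\omega^2\leq4g(g-1)(-\sigma^2)$, and (F2) concludes.

For (2), the Riemann--Roch theorem applied to $p_*\omega_Y$ gives $h^0(\omega_Y)\geq\chi(Y/B)+g(q-1)>0$. Hence, (F3) applies to $\sigma$. Substitute $K_Y\cdot\sigma=2q-2-\sigma^2$ in it.
\end{proof}

\subsection{Constant curves}

Let $K$ be a field and $X$ a curve over $K(T)$ of genus $g\geq1$. We call $X$ {\it constant} if it is the base change of a curve over $K$. Let $Y\to\Pp^1_{\overline K}$ be the relatively minimal fibration with generic fiber $X_{\overline K(T)}$, and set
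\[
\lambda(X)=\chi(Y/\Pp^1).
\]
We say that $X$ {\it has a multiple fiber} if $Y\to\Pp^1$ has one. Neither this property nor $\lambda(X)$ is affected by extending $K$.

\begin{lemma}\label{trichotomy}
If $\lambda(X)=0$ and $X$ has no multiple fiber, then $X$ is constant.
\end{lemma}

\begin{proof}
The minimal regular model of $X$ over $\Pp^1_K$ becomes $Y$ over $\overline K$. Let $X_0$ be its fiber at $0$. By (F1), $Y\to\Pp^1$ is smooth and isotrivial, so it corresponds to a torsor under $\mathrm{Aut}(X_0)$ over $\Pp^1_{\overline K}$. This group is finite, or an extension of a finite group by an elliptic curve $E$. Torsors under $E$ over $\Pp^1_{\overline K}$ have finite order, so they come from $E[n]$ for some $n$. As $\Pp^1_{\overline K}$ is simply connected, our torsor is trivial.

Thus, there is an isomorphism $Y\cong X_0\times\Pp^1$ over $\Pp^1_{\overline K}$ which is the identity above $0$. It is unique, since morphisms $\Pp^1\to\mathrm{Aut}(X_0)$ are constant. Hence, it is defined over $K$.
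\end{proof}

\begin{lemma}\label{mordell}
Assume $\lambda(X)>0$. If $g\geq2$, then $X(K(T))$ is finite. If $g=1$, then $X(K(T))$ is either empty or, after the choice of an origin, a finitely generated group.
\end{lemma}

\begin{proof}
The curve $X$ is not constant over $\overline K(T)$. Apply the Mordell conjecture for function fields \cite{Sam66} if $g\geq2$, and the Lang--N\'eron theorem \cite{LN59} if $g=1$.
\end{proof}

\subsection{Specializations with full monodromy}

The next lemma is contained in the works \cite{Ser97,Ter85,And96} quoted above. We recall the argument.

\begin{lemma}\label{hodge}
Let $k_0\subset\Cc$ be a finitely generated field, $V$ a dense open subset of an affine space over $k_0$, and $\cY\to V$ a smooth projective morphism. There is a Zariski dense set of points $w\in V(k_0)$ with the following property: the class of each divisor of the complex fiber $\cY_w$ remains of type $(1,1)$ under parallel transport along every path in $V(\Cc)$.
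\end{lemma}

\begin{proof}
Let $\Pi$ be the image of the \'etale fundamental group of $V$ acting on $H^2(\cY_w,\Qq_\ell(1))$. As $\Pi$ is a compact $\ell$-adic Lie group, the image of the absolute Galois group of $k_0$ is all of $\Pi$ for $w\in V(k_0)$ outside a thin set; see \cite[\S10.6]{Ser97}. Such points are dense since $k_0$ is Hilbertian.

Fix one of them. A divisor class on $\cY_w$ is defined over a finite extension of $k_0$. It then has a finite orbit under $\Pi$, hence under $\pi_1(V(\Cc),w)$. By the theorem of the fixed part \cite[\S4.1]{Del71}, applied on a finite \'etale cover of $V_\Cc$, it is of type $(1,1)$ everywhere.
\end{proof}

\section{A criterion for extending sections}

Throughout \S3 and \S4, we fix a finitely generated field $k_0\subset\Cc$, a curve $B$ over $k_0$, and a morphism $t:B\to\Pp^1$ over $k_0$ of degree $e\geq1$. We also fix a curve $X$ over $k_0(B)(T)$ of genus $g\geq1$. Set $L=\Cc(B)$. Points and subvarieties are taken over $\Cc$, unless stated otherwise.

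\subsection{A family of graphs}

Set $S=B\times\Pp^1$. Choose a smooth projective threefold $\cX$ and a morphism $\pi:\cX\to S$ with generic fiber $X$, both over $k_0$. The fibers of $\pi$ are connected. A point of $X(L(T))$ is a rational section of $\pi$, and it is defined outside a finite subset of $S$.

Given $N\geq1$, let $H$ be the variety of pairs $w=(a,b)$ of binary forms of degree $N$ with no common zero. It is open in an affine space. To $w\in H$, we attach
\[
s_w=(a/b)\circ t\in L,\qquad \Gamma_w=\text{the graph of }s_w\text{ in }S,\qquad Y_w=\pi^{-1}(\Gamma_w).
\]
We write $\spe_w$ for $\spe_{s_w}$. For general $w$, the curve $\Gamma_w$ is the preimage under $t\times\mathrm{id}$ of a general member of the very ample system $|\cO(N,1)|$ on $\Pp^1\times\Pp^1$.

By Bertini's theorem, there is a dense open subset $H^\circ$ of $H$, defined over $k_0$, over which the schemes $Y_w$ form a smooth projective family of connected surfaces. After shrinking $H^\circ$, each $Y_w\to\Gamma_w\cong B$ is a fibration with generic fiber $X_{s_w}$. Its sections are then the points of $X_{s_w}(L)$.

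\subsection{Finite covers}

\begin{lemma}\label{bertini}
{\rm(1)} Let $Z$ be an irreducible projective surface and $Z\to S$ a dominant morphism of degree at least $2$. For general $w$, no curve in $Z$ maps birationally onto $\Gamma_w$.

\noindent{\rm(2)} Let $\Sigma$ be a finite \'etale scheme over $L(T)$. For general $w$, the map $\spe_w:\Sigma(L(T))\to\Sigma_{s_w}(L)$ is bijective.
\end{lemma}

\begin{proof}
The composite $Z\to\Pp^1\times\Pp^1$ is dominant. By Bertini's irreducibility theorem \cite[Th\'eor\`eme 6.3]{Jou83}, the preimage of $\Gamma_w$ in $Z$ is irreducible for general $w$. Its degree over $\Gamma_w$ is that of $Z$ over $S$, whence (1). For (2), apply (1) to the normalization of $S$ in each residue field of $\Sigma$ other than $L(T)$.
\end{proof}

\subsection{Normal bundles of sections}

\begin{lemma}\label{smooth}
Let $w\in H^\circ$ and let $\sigma$ be a section of $Y_w\to B$. Then, $\pi$ is smooth along $\sigma$, and the line bundle $\sigma^*T_{\cX/S}$ has degree $\sigma^2$, the self-intersection being computed on $Y_w$.
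\end{lemma}

\begin{proof}
At a point of $\sigma$, the image of $d\pi$ contains the tangent line of $\Gamma_w$, because $\sigma$ is a section. It is not contained in this line, because the divisor $\pi^*\Gamma_w$ is smooth. Hence, $d\pi$ is onto. It follows that $\sigma^*T_{\cX/S}$ is the normal bundle of $\sigma$ in $Y_w$.
\end{proof}

Let $F_1$ and $F_2$ be the classes of $B\times\{\mathrm{pt}\}$ and $\{\mathrm{pt}\}\times\Pp^1$. Numerically, one has $\Gamma_w\equiv F_1+eNF_2$.

\begin{lemma}\label{multiple}
If $X$ has a multiple fiber, then $X_{s_w}(L)=\emptyset$ for all $w\in H^\circ$.
\end{lemma}

\begin{proof}
The multiple fiber lies above a point of $\Pp^1(\overline L)$. This point defines an irreducible curve $\Delta\subset S$ which dominates $B$. The geometric generic fiber of $\cX\to B$ is a blow-up of the relatively minimal model, so it has a multiple fiber above the same point. Thus, the image of the smooth locus of $\pi$ misses the generic point of $\Delta$. This image is open, so it misses all of $\Delta$. But $\Gamma_w\cdot\Delta>0$. By Lemma \ref{smooth}, $Y_w\to B$ has no section.
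\end{proof}

\begin{lemma}\label{growth}
There is an integer $c$, independent of $N$, such that $\chi(Y_w/B)=c+eN\lambda(X)$ for all $w\in H^\circ$.
\end{lemma}

\begin{proof}
The perfect complex $R\pi_*\cO_\cX$ on $S$ has rank $1-g$. Let $\mathcal D$ be its determinant. Let $\Gamma\subset S$ be a smooth curve such that $Y=\pi^{-1}(\Gamma)\to\Gamma$ is a fibration of genus $g$. The projection formula gives $R\pi_*\cO_Y=R\pi_*\cO_\cX\otimes^{\mathbf L}\cO_\Gamma$. By the Riemann--Roch theorem on $\Gamma$, we get $\chi(Y/\Gamma)=\mathcal D\cdot\Gamma$.

Taking for $\Gamma$ a general fiber of $S\to B$ yields $\mathcal D\cdot F_2=\lambda(X)$. Taking $\Gamma=\Gamma_w$ yields the lemma, with $c=\mathcal D\cdot F_1$.
\end{proof}

\subsection{The criterion}

Until the end of \S4, we assume that $\lambda(X)>0$ and that $N$ is so large that
\begin{equation}\label{large}
c+eN\lambda(X)>eg^2.
\end{equation}
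By Lemmas \ref{selfint} and \ref{growth}, each section $\sigma$ of $Y_w\to B$, with $w\in H^\circ$, satisfies
\begin{equation}\label{bounds}
e<-\sigma^2\leq C_N.
\end{equation}
The constant $C_N$ does not depend on $w$ or $\sigma$, as Chern numbers are constant in a smooth family.

\begin{proposition}\label{extension}
Let $W$ be an irreducible variety and $W\to H^\circ$, $v\mapsto w(v)$, a dominant morphism. Let $\sigma:W\times B\to\cX$ be a morphism such that $\sigma_v=\sigma(v,\cdot)$ is a section of $Y_{w(v)}\to B$ for each $v\in W$. Then, there exists $Q\in X(L(T))$ such that $\sigma_v=\spe_{w(v)}(Q)$ for all $v\in W$.
\end{proposition}

\begin{proof}
Let $v$ be a point at which $W\to H^\circ$ is smooth, and set $w=w(v)=(a,b)$. By Lemma \ref{smooth}, we have an exact sequence of vector bundles on $B$:
\[
0\longrightarrow\sigma_v^*T_{\cX/S}\longrightarrow\sigma_v^*T_{\cX/B}\longrightarrow s_w^*T_{\Pp^1}=t^*\cO(2N)\longrightarrow0.
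\]
Differentiating $\sigma$ along $W$ gives a map $\delta:T_vW\otimes\cO_B\to\sigma_v^*T_{\cX/B}$. Its composite with the projection to $t^*\cO(2N)$ is the derivative of $s_w$. Explicitly, a tangent vector with image $(\alpha,\beta)$ in $T_wH$ is sent to the pullback of the form $\alpha b-a\beta$.

As $a$ and $b$ are coprime, the resulting map $T_vW\to H^0(\Pp^1,\cO(2N))$ is onto. Therefore, the kernel of $T_vW\otimes\cO_{\Pp^1}\to\cO(2N)$ is isomorphic to $\cO^r\oplus\cO(-1)^{2N}$ for some $r$. The kernel $M$ of $T_vW\otimes\cO_B\to t^*\cO(2N)$ is the pullback of this bundle. It is thus a direct sum of line bundles of degree $0$ or $-e$.

Now, $\delta$ maps $M$ to $\sigma_v^*T_{\cX/S}$, which has degree less than $-e$ by \eqref{bounds}. Hence, $\delta(M)=0$, and $\delta$ has rank $1$ everywhere. So the differential of $\sigma$ has rank $2$ on a dense open subset of $W\times B$. As we are in characteristic zero, the closure $Z$ of the image of $\sigma$ is an irreducible surface.

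The surface $Z$ dominates $S$. For general $w$, it contains a curve $\sigma_v(B)$ mapping isomorphically onto $\Gamma_w$. By Lemma \ref{bertini}, $Z\to S$ is birational. Thus, $Z$ is the closure of the image of a rational section $Q$ of $\pi$, and it coincides with this image outside the preimage of a finite subset of $S$. For every $v\in W$, one has $\sigma_v(B)\subset Z$, that is, $\sigma_v=\spe_{w(v)}(Q)$.
\end{proof}

Fix an ample divisor $A$ on $\cX$. For each integer $d$, the pairs $(w,\sigma)$ with $w\in H^\circ$, $\sigma$ a section of $Y_w\to B$, and $A\cdot\sigma=d$ are parametrized by an open subscheme $\mathrm{Sec}_d$ of a relative Hilbert scheme. It is of finite type over $H^\circ$. Proposition \ref{extension} applies to each irreducible component of $\mathrm{Sec}_d$ that dominates $H^\circ$. We obtain:

\begin{corollary}\label{very general}
Suppose that $w\in H^\circ$ is not in the image of any component of any $\mathrm{Sec}_d$ that fails to dominate $H^\circ$. Then, $\spe_w:X(L(T))\to X_{s_w}(L)$ is onto.
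\end{corollary}

\section{Choosing the specialization point}

Corollary \ref{very general} excludes countably many proper subvarieties of $H^\circ$, which might contain all of $H^\circ(k_0)$. We show that enough $k_0$-rational points satisfy its conclusion nonetheless.

\begin{proposition}\label{choice}
The set of points $w\in H^\circ(k_0)$ such that $\spe_w:X(L(T))\to X_{s_w}(L)$ is bijective is Zariski dense.
\end{proposition}

\subsection{Proof in genus at least 2}

We bound the degree $A\cdot\sigma$. The canonical class of $X$ is ample. Hence, there exist an integer $m\geq1$, a divisor $G$ on $S$, and an effective divisor $D$ on $\cX$ such that
\[
m\,\omega_{\cX/S}+\pi^*G-A\sim D.
\]
After shrinking $H^\circ$, no surface $Y_w$ is a component of $D$.

Let $\sigma$ be a section of $Y_w\to B$. If $\sigma(B)\not\subset D$, then Lemma \ref{smooth} and \eqref{bounds} give
\[
A\cdot\sigma\leq m(-\sigma^2)+G\cdot\Gamma_w\leq mC_N+G\cdot\Gamma_w.
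\]
If $\sigma(B)\subset D$, then $\sigma(B)$ is a component of the curve $D\cap Y_w$, so $A\cdot\sigma\leq A\cdot D\cdot Y_w$. Both bounds are independent of $w$.

Thus, $\mathrm{Sec}_d$ is empty for all but finitely many $d$. By Corollary \ref{very general}, $\spe_w$ is onto for $w$ in a dense open subset of $H^\circ$. Moreover, $X(L(T))$ is finite by Lemma \ref{mordell}, so $\spe_w$ is injective for general $w$. As $H^\circ(k_0)$ is Zariski dense, we are done. \qed

\subsection{Proof in genus 1}

Here, the degrees of the sections may be unbounded. We treat injectivity and surjectivity separately.

\subsubsection{Injectivity}

We show that $\spe_w$ is injective for general $w$, following N\'eron's argument; see \cite[\S11.1]{Ser97}. We may assume that $X$ is an elliptic curve over $L(T)$. The group $\Lambda=X(L(T))$ is finitely generated by Lemma \ref{mordell}. Let $R_1=0,R_2,\dots,R_n$ be representatives of $\Lambda/2\Lambda$. Take $w$ such that Lemma \ref{bertini}(2) applies to all the finite schemes $[2]^{-1}(R_i)$.

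Let $\Lambda_0$ be the kernel of $\spe_w$. It is torsion-free, as specialization is injective on torsion points in characteristic zero. Let $R\in\Lambda_0$, and let $R_i$ be its representative. Then, $\spe_w(R_i)$ is divisible by $2$, so $R_i=0$ by the choice of $w$. Write $R=2R'$ with $R'\in\Lambda$. The point $\spe_w(R')$ is killed by $2$. Again by the choice of $w$, it equals $\spe_w(\tau)$ for some $\tau\in\Lambda$ with $2\tau=0$. Thus, $R=2(R'-\tau)\in2\Lambda_0$. This proves $\Lambda_0=2\Lambda_0$, whence $\Lambda_0=0$.

\subsubsection{Surjectivity}

Apply Lemma \ref{hodge} to the family of surfaces $Y_w$ over $H^\circ$. It suffices to show that $\spe_w$ is onto at each point $w\in H^\circ(k_0)$ that it provides. Fix such a point and a section $\sigma$ of $Y_w\to B$. Let $\Omega\subset H^\circ(\Cc)$ be a small open ball around $w$, and $\cY$ the total space of the family above $\Omega$.

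First, we extend the line bundle $\cO(\sigma)$ to $\cY$. As $\Omega$ is Stein, $H^i(\cY,\cO)$ is the space of holomorphic sections of the vector bundle on $\Omega$ with fibers $H^i(Y_u,\cO)$, $u\in\Omega$. The class of $\sigma$ in $H^2(Y_w,\Zz)=H^2(\cY,\Zz)$ is of type $(1,1)$ on every $Y_u$. Hence, its image in $H^2(\cY,\cO)$ vanishes. By the exponential sequence, this class is the Chern class of a holomorphic line bundle $\mathcal M$ on $\cY$. Since $H^1(\cY,\cO)\to H^1(Y_w,\cO)$ is onto, we may arrange that $\mathcal M|_{Y_w}\cong\cO(\sigma)$.

The bundle $\mathcal M$ has degree $1$ on the smooth fibers of $\cY\to\Omega\times B$, which have genus $1$. On each of them, it is thus the bundle of a unique point. This gives a holomorphic section $P$ of $\cY\to\Omega\times B$ over the locus of smooth fibers. For $u\in\Omega$, the bundle $\mathcal M|_{Y_u}$ is algebraic, so $P(u,\cdot)$ is a point of $X_{s_u}(L)$. Moreover, $P(w,\cdot)=\sigma$.

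By Corollary \ref{very general}, for $u$ outside a meager subset of $\Omega$, one has $P(u,\cdot)=\spe_u(Q)$ for some $Q\in X(L(T))$. The set $X(L(T))$ is countable by Lemma \ref{mordell}. By Baire's theorem, a single $Q$ works for a set of points $u$ which is dense in some non-empty open subset of $\Omega$. Consider the two maps
\[
(u,z)\longmapsto P(u,z)\qquad\text{and}\qquad(u,z)\longmapsto Q(z,s_u(z))
\]
with values in $\cX$. They are holomorphic on the complement of a proper analytic subset of $\Omega\times B$. This complement is connected, and it contains all but finitely many points of $\{w\}\times B$. The two maps agree on a non-empty open subset of it, hence everywhere on it. Setting $u=w$ gives $\sigma=\spe_w(Q)$. \qed

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{thm spec}}

Enlarging the constant field, we may write any function field of characteristic zero as $K=k(B)$, with $B$ a curve over a field $k$. Theorem \ref{thm spec} is then part of the following statement.

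\begin{theorem}\label{precise}
Let $K=k(B)$ be as above and $t\in K\setminus k$. Let $X$ be a curve over $K(T)$ of genus at least $1$, and $\Sigma$ a finite \'etale scheme over $K(T)$. For every sufficiently large $N$, there exist infinitely many $s\in k(t)$ of degree $N$ such that both maps $X(K(T))\to X_s(K)$ and $\Sigma(K(T))\to\Sigma_s(K)$ are bijective.
\end{theorem}

\begin{proof}
All the data come from a finitely generated subfield $k_0$ of $k$. Embed $k_0$ in $\Cc$, and use the notation of \S3. By Lemma \ref{trichotomy}, one of the following three cases occurs.

\noindent(a) The curve $X$ is constant. As there is no non-constant map from $\Pp^1$ to a curve of positive genus, $\spe_w$ is bijective for general $w$.

\noindent(b) The curve $X$ has a multiple fiber. By Lemma \ref{multiple}, the target of $\spe_w$ is empty for $w\in H^\circ$. So is the source, and $\spe_w$ is bijective.

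\noindent(c) One has $\lambda(X)>0$. Then, \eqref{large} holds for large $N$, and Proposition \ref{choice} applies.

In each case, combine this with Lemma \ref{bertini}(2). We obtain infinitely many $s\in k_0(t)$ of degree $N$ for which the specialization maps of $X$ and $\Sigma$ are bijective over $L=\Cc(B)$.

Fix such an $s$. Let $k_1$ be a finitely generated subfield of $k$ containing $k_0$, and extend the embedding $k_0\to\Cc$ to $k_1$. The two bijections commute with $\mathrm{Aut}(\Cc/k_1)$. The fixed fields of this group in $L$ and $L(T)$ are $k_1(B)$ and $k_1(B)(T)$. Taking fixed points, we see that both maps are bijective over $k_1(B)$. As $K$ is the directed union of the fields $k_1(B)$, they are bijective over $K$.
\end{proof}

\subsection{Proof of Corollary \ref{cor}}

Part (2) is immediate, since specialization is a group homomorphism.

For part (1), let $C$ be the possibly singular affine curve $F=0$ over $K(T)$. Let $\Sigma$ be its reduced singular locus, $X$ the smooth completion of $C\setminus\Sigma$, and $\partial=X\setminus(C\setminus\Sigma)$. Spread these schemes out. For all but finitely many $s\in K$, the solutions of $F(s,x,y)=0$ in $K^2$ are the $K$-points of $\Sigma_s$ and those of $X_s\setminus\partial_s$.

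Take $s$ as in Theorem \ref{precise}, outside the finitely many exceptional values, and a solution $P$ of $F(s,x,y)=0$. If $P\in\Sigma_s(K)$, then $\Sigma(K(T))$ is not empty. Otherwise, $P=\spe_s(Q)$ for some $Q\in X(K(T))$, and $Q\notin\partial$ since $P\notin\partial_s$. In both cases, $C$ has a $K(T)$-point. \qed

\subsection{Proof of Theorem \ref{thm bij}}

Suppose that $f$ is injective and omits only finitely many values. Let $C$ be the affine curve $f(x,y)=T$ over $K(T)$. It is smooth and integral, with function field $K(x,y)$.

First, assume that $C$ is not geometrically irreducible. Then, some $\theta\in K(x,y)\setminus K(f)$ is algebraic over $K(f)$. After scaling, $\theta$ is integral over $K[f]$, so it lies in $K[x,y]$. Its minimal polynomial $\mu(T,Y)\in K[T,Y]$ has degree at least $2$ in $Y$, and $\mu(f,\theta)=0$. Hence, $\mu(s,Y)$ has a root in $K$ for every value $s$ of $f$. This contradicts the fact that function fields are Hilbertian \cite[Theorem 13.4.2]{FJ08}.

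Next, assume that $C$ is geometrically irreducible of genus $0$. For all but finitely many $s\in K$, the fiber $f=s$ is a dense open subset of a smooth conic. If it has one $K$-point, then it has infinitely many. By injectivity, $f$ takes only finitely many values, which is absurd.

Finally, assume that $C$ is geometrically irreducible of genus at least $1$. By Corollary \ref{cor}(1), there exist $\xi,\eta\in K(T)$ with $f(\xi,\eta)=T$. By injectivity, $(\xi(s),\eta(s))$ is the only point of $K^2$ above $s$, unless $s$ is a pole of $\xi$ or $\eta$. So $K^2$ is contained in the union of the curve parametrized by $(\xi,\eta)$ and finitely many fibers of $f$. This is impossible, as $K^2$ is Zariski dense in the plane. \qed

\section{Appendix: on the assumptions}

\subsection{The characteristic}

Let $k$ be a perfect field of characteristic $2$ and $K=k(t)$. Then, $K=K^2\oplus tK^2$, where $K^2$ now denotes the subfield of squares. So $x^2+ty^2$ induces a bijection $K\times K\to K$. We do not know whether a polynomial bijection exists over $\mathbb F_q(t)$ for odd $q$.

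\subsection{The genus}

Corollary \ref{cor}(1) fails in genus $0$. Take $K=\Cc(t)$. By Tsen's theorem, $x^2-ty^2=s$ has a solution for every $s\in K$. However, $x^2-ty^2=T$ has none in $K(T)$, since the non-zero values of the left-hand side have even $T$-adic valuation.

\subsection{Number fields}

Our method uses the fact that the elements of $K$ of a given height move in an algebraic family, which has no counterpart over a number field. In fact, the analog of Theorem \ref{thm spec} over $\Qq$ is expected to be false in genus 1. The elliptic curve $y^2=x^3-(7+7T^4)^2x$ has rank $0$ over $\Qq(T)$, while the parity conjecture gives positive rank at every $s\in\Qq$; see \cite{CS82}.

\end{document}
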